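\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\rd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\jj}{\mathsf j}
\newcommand{\e}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\dd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Bulk universality for complex symmetric\\ and complex self-dual random matrices}
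\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the bulk eigenvalues of complex symmetric and of complex self-dual random matrices converge, at the scale of their spacing, to a point process which depends only on the symmetry. These are the non-Hermitian classes $\mathrm{AI}^\dagger$ and $\mathrm{AII}^\dagger$, whose universality was conjectured in \cite{HKKU}. Earlier theorems concerned the Ginibre class. The entries may be discrete, and only their first two moments are prescribed. The limit is the zero set of an explicit random entire function. The proof combines (1) the transport of a regularized determinant along characteristics, as in \cite{BM}, (2) a resulting bound on approximate null vectors, (3) a monotone comparison of the smallest singular values, (4) moment matching.
\end{abstract}

\tableofcontents

\section{Introduction}

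Local statistics of Hermitian random matrices fall into Dyson's three classes. Non-Hermitian matrices are also expected to show three kinds of statistics at a generic point of the spectrum. One of them is now well understood, and this paper treats the other two. We first review both situations.

\subsection{Matrices without symmetry}

Ginibre \cite{Gin} computed the eigenvalue correlations of a matrix with independent complex Gaussian entries. Using Girko's Hermitization \cite{Gir}, Tao and Vu \cite{TV} showed that the local correlations are unchanged when the entries match four Gaussian moments. Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES} removed this condition at the edge.

The bulk is harder, because the eigenvalues of a non-Hermitian Brownian motion satisfy no closed equation. It was settled by Maltsev and Osman \cite{MO}, and then for real matrices in \cite{DY,Osm1} and for sparse ones in \cite{Osm2}. These proofs start from an exact formula for the correlation functions of a Gaussian-divisible matrix, given by the partial Schur decomposition.

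\subsection{Matrices with a transposition symmetry}

Hamazaki, Kawabata, Kura and Ueda \cite{HKKU} argued that transposition is the only symmetry which affects the bulk statistics; see also \cite{JPP}. This gives two further classes, represented by complex symmetric matrices ($\mathrm{AI}^\dagger$) and complex self-dual matrices ($\mathrm{AII}^\dagger$). They play for open quantum systems the role that the orthogonal and symplectic ensembles play for closed ones. Simulations of Gaussian matrices, Bernoulli matrices and many-body systems led these authors to conjecture that the local statistics are universal within each class.

For the Gaussian ensembles of these classes, averages of characteristic polynomials were computed in \cite{AAKP,For,KKR}, and the mean density in the symmetric case in \cite{AFS}. We know of no earlier proof of universality, nor of the existence of a limiting point process in the Gaussian case. The Schur decomposition does not respect the symmetry, since a unitary conjugate of a symmetric matrix is in general not symmetric.

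\subsection{Statement of results}

We treat both classes at once. Let $k=1$ in the symmetric case and $k=2$ in the self-dual case, and put $\vs=(-1)^{k+1}$, $\beta=k^2$. All dimensions are multiples of $k$, and indices are grouped into consecutive \emph{blocks} of size $k$. Let
\[
\cM_d=\{P\in\C^{d\times d}:P^T=\vs P\},\qquad
\jj=1\ \ (k=1),\qquad \jj=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\ \ (k=2),
\]
and let $J=\diag(\jj,\dots,\jj)$, in any dimension. For $P\in\cM_d$, let $\dd(P)$ be the determinant if $k=1$ and the Pfaffian if $k=2$. For a set $I$ of blocks, $P_I$ is the corresponding principal submatrix.

\begin{definition}\label{def}
A random $M\in\cM_N$ is admissible if its entries $(M_{ab})_{a\le b}$ are independent and centered, $\E|\sqrt N M_{ab}|^r\le C_r$ for every $r\geq1$ with constants independent of $N$, and
\[
\E M_{ab}^2=0,\qquad \E|M_{ab}|^2=1/N\qquad(a<b).
\]
Let $\mathsf G=\vs\mathsf G^T$ be the infinite centered complex Gaussian matrix with
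\begin{equation}\label{cov}
\E\,\mathsf G_{ab}\mathsf G_{a'b'}=0,\qquad \E\,\mathsf G_{ab}\overline{\mathsf G_{a'b'}}=\delta_{aa'}\delta_{bb'}+\vs\,\delta_{ab'}\delta_{ba'}.
\end{equation}
We call $M$ Gaussian if $\sqrt NM$ has the law of the $N\times N$ corner of $\mathsf G$.
\end{definition}

The matrix $X=J^{-1}M$ is complex symmetric for $k=1$. For $k=2$ it is self-dual, meaning $X^T=JXJ^{-1}$. Since $\det(X-w)=\dd(M-wJ)^k$, its eigenvalues are the zeros $\sigma_1,\dots,\sigma_{N/k}$ of $\dd(M-wJ)$, each repeated $k$ times.

To describe the limit we need two known facts. First \cite{Hua}, for every $Y\in\cM_N$ there are a unitary $U$ and $0\le\lambda_1\le\dots\le\lambda_{N/k}$ with
\begin{equation}\label{normal}
U^TYU=\diag(\lambda_1\jj,\dots,\lambda_{N/k}\jj).
\end{equation}
The $\lambda_i$ are the singular values of $Y$, each of multiplicity $k$, and the columns of $U$ are right singular vectors. With $\rd U$ the Haar measure, Lebesgue measure on $\cM_N$ is the image of a multiple of
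\begin{equation}\label{jac}
\prod_{i<j}|\lambda_i^2-\lambda_j^2|^\beta\prod_i\lambda_i\,\rd\lambda_i\ \rd U .
\end{equation}
For a Gaussian matrix, the $\lambda_i^2$ therefore form a $\beta$-Laguerre ensemble with a purely exponential weight. Second, by \cite[Theorem 1]{RR} with parameter $a=2/\beta-1$, the sequence $(N\lambda_i)_{i\geq1}$ of this ensemble converges in finite-dimensional distributions. We denote the limit by $(\fs_i)_{i\ge1}$, take it independent of $\mathsf G$, and set
\begin{equation}\label{F}
F(\zeta)=\lim_{l\to\infty}F_l(\zeta),\qquad
F_l(\zeta)=\sum_{I\subset\{1,\dots,l\}}(-\zeta)^{|I|}\,\frac{\dd(\mathsf G_I)}{\prod_{i\in I}\fs_i}.
\end{equation}
Appendix B shows that the limit exists almost surely, locally uniformly on $\C$. Thus $F$ is entire and $F(0)=1$.

\begin{theorem}\label{main}
Let $M$ be admissible, let $\kappa>0$, and let $z=z_N$ be deterministic with $|z|\le1-\kappa$. As $N\to\infty$,
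\begin{equation}\label{conv}
\sum_{i=1}^{N/k}\delta_{\sqrt N(\sigma_i-z)}\longrightarrow\sum_{\zeta:\,F(\zeta)=0}\delta_\zeta
\end{equation}
in distribution for the vague topology, zeros being counted with multiplicity.
\end{theorem}

The limit depends neither on $z$ nor on the laws of the entries, which proves the conjectured bulk universality within each of the two classes. In particular, the theorem covers the Bernoulli entries $(\pm1\pm\ii)/\sqrt{2N}$.

\begin{remark}
Replacing $z$ by $z+\zeta_0/\sqrt N$ shows that the limit is translation invariant. It is rotation invariant because $e^{\ii\theta}\mathsf G$ has the law of $\mathsf G$. It is almost surely nonempty by Picard's theorem, because $F(\zeta)$ is an affine function of $\mathsf G_{1k}$ with slope $-\zeta/\fs_1+O(\zeta^2)$. Simulations \cite{HKKU} indicate that the two limits differ from each other and from the Ginibre process, even after rescaling. We do not prove this here, and we do not treat the edge.
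\end{remark}

\subsection{Outline of the proof}

We start from the idea behind the central limit theorem of Bourgade and Mody \cite{BM} for Wigner determinants. After a Gaussian noise of variance $\tau=N^{-\e}$ is added, the dependence of an almost microscopic log-determinant on the initial matrix can be read at the other end of a characteristic, at distance of order $\tau$ from the spectrum. Moment matching for regularized determinants then removes the noise. In \cite{BM} this is done for two coupled flows, with the advection equation of \cite{Bou}. We apply it to one flow, and treat the transported determinant as the partition function of a Gaussian measure on approximate null vectors.

\medskip\noindent\emph{First step: transport.} Let $Y$ be the matrix $M-zJ$ after the noise has been added. In Section \ref{s:transport} we express $\log\det(YY^*+\eta^2)$ through the initial matrix, up to an error $N^{o(1)}$. For a similar computation with independent entries, see \cite{CL}. In Section \ref{s:null} we compare this value with a first moment. The outcome is that a given bounded bilinear form is at most of order $\tau^{-5}\sqrt\eta$ on \emph{all} unit vectors with $|Yv|\le\eta$. For independent entries, bounds of this type come from multi-resolvent local laws \cite{CEHS,Osm2}, which we do not need. Our first moment is a spherical integral of the kind used in \cite{MO,AFS}.

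\medskip\noindent\emph{Second step: universality after adding noise.} In Section \ref{s:noise} we condition on all but the $N^{1/10}$ smallest singular values and their vectors, as is done for eigenvalues in \cite{ERSY,BEY}. By the first step, the remaining vectors form a nearly Haar distributed basis of their span. The remaining singular values nearly follow a Gibbs measure, which is monotone and homogeneous in its boundary condition. This identifies their limit, and takes the place of the coupling in \cite{BM}. In this basis $\sqrt NJ$ looks like a multiple of $\mathsf G$, and an expansion in principal minors leads to \eqref{F}. Related expansions appear in \cite{Kri,BCG}.

\medskip\noindent\emph{Third step: moment matching.} In Section \ref{s:end} we compare regularized determinants with and without noise, following \cite{EYY,TV,BM}. We remove the regularization by subharmonicity, so no separate bound on the least singular value of a discrete matrix is required.

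\subsection{Notation}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $x\prec y$ or $x=O_\prec(y)$ if $|x|\le N^{\delta}y$ w.o.p.\ for every $\delta>0$. Constants $c,C$ may change from line to line, and all estimates are uniform in $|z|\le1-\kappa$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. The usual norm bound for Wigner matrices, applied to the real and imaginary parts, gives $\|M\|\le C$ w.o.p.

For $Y=M-wJ$ and $\eta>0$, set
\[
R=(YY^*+\eta^2)^{-1},\qquad q(w,\eta)=\frac\eta N\Tr R,\qquad L(w,\eta)=\log\det(YY^*+\eta^2),
\]
\[
H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad G=(H-\ii\eta)^{-1}.
\]
Then $(Y^*Y+\eta^2)^{-1}=R^T$, $L=\log|\det(H-\ii\eta)|$ and $\partial_\eta L=2Nq$. Direct differentiation gives, for any matrix $B$,
\begin{equation}\label{levi}
\partial_\zeta\partial_{\bar\zeta}\log\det\big((Y+\zeta B)(Y+\zeta B)^*+\eta^2\big)\Big|_{\zeta=0}=\eta^2\Tr(RBR^TB^*)\ge0 .
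\end{equation}
Let $p=p(w,\eta)$ be the positive solution of
\begin{equation}\label{p}
p=\frac{y}{|w|^2+y^2},\qquad y=\eta+p.
\end{equation}
It is unique, because \eqref{p} reads $1=\eta/y+1/(|w|^2+y^2)$. For $w$ in a compact subset of the open unit disc, $p$ is smooth up to $\eta=0$, $p\le1$, and $p\geq c$ when $\eta\le1$. We write $p_0=p(z,0)=\sqrt{1-|z|^2}$. Finally, we fix
\begin{equation}\label{param}
\e=10^{-3},\qquad\tau=N^{-\e},\qquad K=N^{6\e},\qquad m=N^{1/20},\qquad n=\lfloor N^{1/10}\rfloor .
\end{equation}

\section{Transport of the Determinant}\label{s:transport}

Our only a priori estimate is the following weak local law, proved in Appendix A.

\begin{lemma}\label{local}
Let $M$ be admissible and $\kappa,\delta>0$. Simultaneously for all $|w|\le1-\kappa$ and $\eta\ge N^{-1+\delta}$,
\[
|q(w,\eta)-p(w,\eta)|\prec\frac1{\sqrt{N(\eta\wedge1)}},\qquad\max_a|G_{aa}|\prec1 .
\]
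\end{lemma}

We now define the flow. Let $\chi_{ab}=\chi_{ba}$ be independent $\{0,1\}$-valued variables of mean $(1-\tau)^3$. Let $B_t$ be a Brownian motion in $\cM_N$ such that $B_1$ is Gaussian in the sense of Definition \ref{def}. With $M,\chi,B$ independent, set
\begin{equation}\label{flow}
(M_0)_{ab}=(1-\tau)^{-1}\chi_{ab}M_{ab},\qquad M_t=M_0+B_t\quad(0\le t\le\tau).
\end{equation}
Then $(1-\tau+t)^{-1/2}M_t$ is admissible, uniformly in $t$. The role of $\chi$ is to give $M_\tau$ the same third moments as $M$. We write $L_t,q_t$ for the quantities associated with $M_t$.

\begin{proposition}\label{transport}
Let $N^{-1+\e}\le\eta\le1$. Simultaneously for all $|w|\le1-\kappa/2$, with $p=p(w,\eta)$,
\[
L_\tau(w,\eta)=L_0(w,\eta+p\tau)-Np^2\tau+O_\prec(1).
\]
\end{proposition}

\begin{proof}
Both sides are $N^C$-Lipschitz in $w$, so we may fix $w$. By It\^o's formula, \eqref{cov} and \eqref{levi}, at fixed $\eta$ we have
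\begin{equation}\label{ito}
\rd L_t=2\re\Tr(Y^*R\,\rd B_t)+\frac{\eta^2}N\big((\Tr R)^2+\vs\Tr R^2\big)\rd t .
\end{equation}
We follow the characteristic $\eta_t=\eta+p(\tau-t)$ and abbreviate $q_t=q_t(w,\eta_t)$. Since $\eta_t^2\Tr R^2\le\Tr R$,
\[
\rd\big(L_t(w,\eta_t)\big)=\rd\mathcal N_t+\big(N(q_t-p)^2-Np^2+O(q_t/\eta_t)\big)\rd t,
\]
where the martingale $\mathcal N$ satisfies $\rd\langle\mathcal N\rangle_t\le CN^{-1}\|Y^*R\|_2^2\,\rd t\le C(q_t/\eta_t)\rd t$.

By scaling, Lemma \ref{local} approximates $q_t$ by the solution $\tilde p$ of $\tilde p=y/(|w|^2+y^2)$ with $y=\eta_t+(1-\tau+t)\tilde p$. This solution is $p$, because $\eta_t+(1-\tau+t)p=\eta+p$. Hence $N(q_t-p)^2\prec1/\eta_t$ and $q_t\prec1$ for each $t$. These variables are bounded by $N^C$, so the same bounds hold in every $L^r(\P)$ up to a factor $N^{o(1)}$. As $\int_0^\tau\rd t/\eta_t\le C\log N$, the inequalities of Minkowski and Burkholder--Davis--Gundy finish the proof.
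\end{proof}

\section{Approximate Null Vectors}\label{s:null}

In this section and the next, $A=M_0-zJ$ and $Y=M_\tau-zJ=A+B_\tau$. We omit $z$ from $L_t$, $q_t$ and $p$ when it is the first argument.

\begin{proposition}\label{null}
There is a constant $C_1$ with the following property. Let $T\in\cM_N$ be a function of $M_0$ with $\|T\|\le1$. Then w.o.p., for all $\eta\ge N^{-1+\e}$ and all unit vectors $v,v'$ with $|Yv|,|Yv'|\le\eta$,
\[
|v^TTv'|\le C_1\tau^{-5}\sqrt\eta .
\]
\end{proposition}

\begin{proof}
By a union bound over dyadic values, it is enough to treat one $\eta\le1$. Put $\rho=C_1\tau^{-5}\sqrt\eta$. For $P\in\cM_N$ and $V\in\C^{N\times k}$, define the complex quadratic form $b_P$ by $V^TPV=b_P(V)\jj$. Consider
\[
\Phi(V)=\exp\Big(-\frac N\eta\big(\|YV\|_2^2+\eta^2\|V\|_2^2\big)\Big),\qquad
Z=\int\Phi\,\rd V=\Big(\frac{\pi\eta}N\Big)^{kN}e^{-kL_\tau(\eta)},
\]
and the Gaussian probability measure $\gamma=Z^{-1}\Phi\,\rd V$. By Lemma \ref{local}, there is $c_0>0$ such that $2c_0\le q_\tau(\eta)\le2$ w.o.p. Let
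\[
\mathcal S=\{V:\ c_0\le V^*V\le4,\ |b_T(V)|\ge\rho/4\}.
\]
We show that one exceptional pair $v,v'$ forces a lower bound on $\gamma(\mathcal S)$, and then that this lower bound fails w.o.p.

\medskip\noindent\emph{Lower bound.} Suppose that $|v^TTv'|>\rho$ for a pair as in the statement. Then there is $V_0$ with
\[
\|V_0\|_2\le1,\qquad\|YV_0\|_2\le\eta,\qquad|b_T(V_0)|\ge\rho/2 .
\]
Indeed, take one of $(v\pm v')/2$ if $k=1$, and $(v,v')/\sqrt2$ if $k=2$.

Under $\gamma$ the columns of $V$ are independent with covariance $\eta R^T/N$. This matrix has trace $q_\tau(\eta)$ and norm at most $1/(N\eta)$. So $V^*V=q_\tau(\eta)+o(1)$ and $V^*V_0=o(1)$ with $\gamma$-probability $1-o(1)$. In that case the Gram matrices of $V$ and $V\pm V_0$ lie between $c_0$ and $4$. Since
\[
b_T(V+V_0)+b_T(V-V_0)-2b_T(V)=2b_T(V_0),
\]
one of these three points then belongs to $\mathcal S$. Hence $\gamma(\mathcal S-jV_0)\ge1/4$ for some $j\in\{0,\pm1\}$. The translate of $\gamma$ by $\pm V_0$ has a density with respect to $\gamma$ whose second moment is $\Phi(V_0)^{-2}\le e^{4N\eta}$. By Cauchy--Schwarz,
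\begin{equation}\label{lower}
\gamma(\mathcal S)\ge e^{-4N\eta}/16 .
\end{equation}

\noindent\emph{Averaging over the noise.} We condition on $M_0$, with $\|A\|\le C$, so that $\mathcal S$ is deterministic. Write $V=\Theta r^{1/2}$ with $r=V^*V$ and $\Theta^*\Theta=1$. Then $\rd V=c_N\det(r)^{N-k}\rd r\,\rd\Theta$, where $\rd\Theta$ is the uniform probability measure on frames. The constant $c_N$ will cancel. Since $b_T(V)=\det(r)^{1/k}b_T(\Theta)$, we have $|b_T(\Theta)|\ge\rho/16$ on $\mathcal S$.

With the orthogonal projection $\Pi=1-\bar\Theta\Theta^T$,
\[
\|YV\|_2^2=\|\Pi Y\Theta r^{1/2}\|_2^2+|b_Y(\Theta)|^2\Tr r,\qquad
\|\Pi A\Theta\|_2^2=\|A\Theta\|_2^2-k|b_A(\Theta)|^2 .
\]
The law of $B_\tau$ is invariant under $B\mapsto U^TBU$ for unitary $U$. Therefore $\Pi B_\tau\Theta$ consists of $k(N-k)$ independent complex Gaussians of variance $\tau/N$, and $b_{B_\tau}(\Theta)$ is independent of them, with variance $2\tau/(kN)$. For a complex Gaussian $g$ of variance $\sigma$, and $h>0$,
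\[
\E e^{-h|a+g|^2}=\frac1{1+h\sigma}\exp\Big(-\frac{|a|^2}{\sigma+1/h}\Big)
\le\Big(1\wedge\frac1{h\sigma}\Big)\exp\Big(-\frac{|a|^2}\sigma+\frac{|a|^2}{h\sigma^2}\Big).
\]
We apply this in an eigenbasis of $r$, where every $h$ is at least $c_0N/\eta$. For $V\in\mathcal S$ we find
\[
\E\Phi(V)\le\frac{(\eta/\tau)^{k(N-k)}}{\det(r)^{N-k}}\exp\Big(-\frac N\tau\mathcal H(\Theta)+\frac{CN\eta}{\tau^2}\Big),\qquad
\mathcal H(\Theta)=\|A\Theta\|_2^2-\frac k2|b_A(\Theta)|^2 .
\]
Integration over $r$ gives
\begin{equation}\label{annealed}
\E\int_{\mathcal S}\Phi\,\rd V\le N^Cc_N\Big(\frac\eta\tau\Big)^{kN}e^{CN\eta/\tau^2}\int_{|b_T(\Theta)|\ge\rho/16}e^{-N\mathcal H(\Theta)/\tau}\,\rd\Theta .
\end{equation}

\noindent\emph{The integral over frames.} Let $x=(\eta+p\tau)^2$, so that $c\tau^2\le x\le4$. For $u\in\C$, define a real quadratic form on $\C^{N\times k}\simeq\mathbb R^{2kN}$ by
\[
Q_u(V)=\|AV\|_2^2-k\re\big(\bar u\,b_A(V)\big)+\big(x+|u|^2/2\big)\|V\|_2^2 .
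\]
On frames, $Q_u(\Theta)=\mathcal H(\Theta)+kx+\frac k2|u-b_A(\Theta)|^2$. Consequently
\begin{equation}\label{HS}
e^{-N\mathcal H(\Theta)/\tau}=e^{kNx/\tau}\,\frac{kN}{2\pi\tau}\int_\C e^{-NQ_u(\Theta)/\tau}\,\rd^2u .
\end{equation}
We identify real quadratic forms with symmetric matrices. Let $a_1,\dots,a_N$ be the singular values of $A$, with multiplicity. Putting $A$ in the form \eqref{normal}, we see that the eigenvalues of $Q_u$ are $a_j^2+x+|u|^2/2\pm a_j|u|$, each taken $k$ times. In particular $Q_u\ge x$, and
\begin{equation}\label{detQ}
(\det Q_u)^{-1/2}=\prod_{j=1}^N\Big((a_j^2+x)^2+x|u|^2+\frac{|u|^4}4\Big)^{-k/2}
\le e^{-kL_0(\sqrt x)}\big(1+cx|u|^2\big)^{-kN/2}.
\end{equation}

For $\omega\in\{\pm1,\pm\ii\}$, let $\mathsf T_\omega$ be the form $\re(\omega b_T)$, which has norm at most $1$. Put $\theta=\tau^4\sqrt\eta$, so that $\theta\le x/2$ for large $N$. Then
\begin{equation}\label{tilt}
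\mathbf 1_{|b_T(\Theta)|\ge\rho/16}\le\sum_\omega\exp\Big(\frac{N\theta}\tau\Big(\mathsf T_\omega(\Theta)-\frac\rho{32}\Big)\Big).
\end{equation}
The map $V\mapsto\ii V$ preserves $Q_0$ and changes the sign of $\mathsf T_\omega$, so $\Tr(Q_0^{-1}\mathsf T_\omega)=0$. Moreover $\|Q_u^{-1}-Q_0^{-1}\|\le C(|u|\wedge1)/x^2$. Expanding the logarithm, we obtain for $Q=Q_u-\theta\mathsf T_\omega$
\[
(\det Q)^{-1/2}\le(\det Q_u)^{-1/2}\exp\Big(\frac{CN}{x^2}\big(\theta(|u|\wedge1)+\theta^2\big)\Big).
\]
We use $(1+cx|u|^2)^{-kN/4}\le e^{-c'Nx(|u|\wedge1)^2}$ to absorb the term which is linear in $|u|\wedge1$. This costs $CN\theta^2/x^5\le CN\eta/\tau^2$ in the exponent. With \eqref{detQ},
\begin{equation}\label{detQ2}
(\det Q)^{-1/2}\le e^{-kL_0(\sqrt x)+CN\eta/\tau^2}\big(1+cx|u|^2\big)^{-kN/4}.
\end{equation}
On the shell $\|r-1\|\le N^{-2}(1+|u|^2)^{-1}$ we have $N|Q(V)-Q(\Theta)|/\tau\le C$ and $\det(r)^{N-k}\ge c$. Restricting the Gaussian integral $\int e^{-NQ/\tau}\rd V$ to this shell shows that
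\begin{equation}\label{shell}
c_N\int e^{-NQ(\Theta)/\tau}\rd\Theta\le N^C(1+|u|^2)^4\Big(\frac{\pi\tau}N\Big)^{kN}(\det Q)^{-1/2}.
\end{equation}
We insert \eqref{HS}, \eqref{tilt}, \eqref{shell} and \eqref{detQ2} in \eqref{annealed}. The remaining integral over $u$ is at most $N^C$. Also $x/\tau\le p^2\tau+3\eta/\tau$ and $\theta\rho/\tau=C_1\eta/\tau^2$. As $N\eta\ge N^\e$, powers of $N$ can be absorbed in the exponent, and
\[
\E\int_{\mathcal S}\Phi\,\rd V\le\Big(\frac{\pi\eta}N\Big)^{kN}\exp\Big(-k\big(L_0(\eta+p\tau)-Np^2\tau\big)+\Big(C-\frac{C_1}{32}\Big)\frac{N\eta}{\tau^2}\Big),
\]
where $C$ does not depend on $C_1$.

\medskip\noindent\emph{Comparison with the partition function.} By Markov's inequality, $\int_{\mathcal S}\Phi$ exceeds this bound by a factor $e^{N\eta}$ with probability at most $e^{-N^\e}$. By Proposition \ref{transport}, w.o.p.\ $L_\tau(\eta)\le L_0(\eta+p\tau)-Np^2\tau+N\eta$. Dividing by $Z$, we get w.o.p.
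\[
\gamma(\mathcal S)\le\exp\big((C+3-C_1/32)N\eta/\tau^2\big).
\]
For large $C_1$ this is incompatible with \eqref{lower}.
\end{proof}

\section{Universality after Adding Noise}\label{s:noise}

This section is devoted to the following statement.

\begin{proposition}\label{divisible}
The convergence \eqref{conv} holds for $M_\tau$.
\end{proposition}

Given $M_0$, we sample $(U,\lambda)$ with density proportional to $\exp(-N\|Y-A\|_2^2/(2\tau))$ with respect to \eqref{jac}, where $Y$ is defined by \eqref{normal}. This gives $Y$ its correct law. Let $s_i=N\lambda_i$, and let $S$ be the diagonal matrix equal to $s_i$ on block $i$. Then
\begin{equation}\label{pencil}
N\,U^T\Big(Y-\frac\zeta{\sqrt N}J\Big)U=SJ-\zeta\Omega,\qquad \Omega=\sqrt N\,U^TJU .
\end{equation}
The points on the left of \eqref{conv} are therefore the zeros of $\dd(SJ-\zeta\Omega)$.

\subsection{A priori bounds}

\begin{lemma}\label{count}
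There is a deterministic $\delta_N\to0$ such that w.o.p.
\[
\#\{a:S_{aa}\le u\}\le4u\quad(u\ge N^\e),\qquad
\Big|\frac{p_0s_j}j-\frac{\pi k}2\Big|\le\delta_N\quad(n\le j\le n^4).
\]
In particular $s_j\ge j/4$ for all $j\ge n$.
\end{lemma}

\begin{proof}
We work on the event that $|q_\tau-p|\le N^{-\e/3}$ for all $\eta\ge N^{-1+\e}$. The first count is at most $2uq_\tau(u/N)\le4u$.

For the second claim, take any sequence of matrices from these events and any sequence $u\in[n^{1/2},n^5]$. The measures $\mu_N=(p_0u)^{-1}\sum_a\delta_{S_{aa}/u}$ satisfy
\[
\int\frac v{x^2+v^2}\,\mu_N(\rd x)=\frac{q_\tau(uv/N)}{p_0}\to1\qquad\text{for every }v>0 .
\]
By the continuity theorem for Stieltjes transforms in the variable $x^2$, they converge vaguely to $(2/\pi)\rd x$ on $[0,\infty)$. The sequences were arbitrary, so $\#\{a:S_{aa}\le u\}=(2/\pi+o(1))p_0u$ uniformly on the event and in $u$. Inverting this relation gives the claim.
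\end{proof}

Let $\mu\in\{m,n\}$. We sort the indices into $O(\log N)$ \emph{levels} $\alpha\in\{\mu,2\mu,4\mu,\dots\}$, the level of $a$ being the least $\alpha$ with $S_{aa}\le\alpha$. Apply Proposition \ref{null} with $T=J$, together with Lemma \ref{count}. W.o.p., the submatrices of $\Omega$ between levels $\alpha\ge\alpha'$ satisfy
\begin{equation}\label{blocks}
\|\Omega^{\alpha\alpha'}\|\le C\tau^{-5}\sqrt\alpha,\qquad\|\Omega^{\alpha\alpha'}\|_2^2\le C\tau^{-10}\alpha\alpha'.
\end{equation}
The second bound holds because the rank is at most $4\alpha'$. Summing over levels, we get
\begin{equation}\label{Gamma}
\|\Gamma_\mu\|\le K/\sqrt\mu,\qquad\|\Gamma_\mu\|_2\le K,\qquad\text{where }\ \Gamma_\mu=(S^2+\mu^2)^{-1/4}\,\Omega\,(S^2+\mu^2)^{-1/4}.
\end{equation}

\subsection{The smallest singular values and their vectors}

Let $d=kn$. Let $\cF$ be generated by $M_0$, the $s_j$ with $j>n$, and the last $N-d$ columns of $U$. Write the first $d$ columns as $U_0W$, where $U_0$ is an $\cF$-measurable orthonormal basis of their span and $W\in\mathrm U(d)$. Put $x_i=s_i^2$ and $\mathbf y=(x_j)_{n<j\le n^4}$. Let $\nu_{\mathbf y}$ be the probability measure on $0<x_1<\dots<x_n<x_{n+1}$ with density proportional to
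\begin{equation}\label{gibbs}
\prod_{i\le n}\ \prod_{i<j\le n^4}(x_j-x_i)_+^\beta .
\end{equation}

\begin{lemma}\label{conditional}
On an event in $\cF$ of overwhelming probability, the conditional law of $((x_i)_{i\le n},W)$ given $\cF$ has density $1+O(1/n)$ with respect to the product of $\nu_{\mathbf y}$ and the Haar measure.
\end{lemma}

\begin{proof}
Consider the event that $s_{n+1}\le Cn$, that $s_j\ge j/4$ for $j>n$, and that $\|U_0^TAU_0\|\le K\sqrt{n/N}$. It belongs to $\cF$. It holds w.o.p.\ by Lemma \ref{count} and by Proposition \ref{null} applied to $T=A/(1+\|A\|)$.

Expand $\|Y-A\|_2^2$ and use \eqref{jac}. The density in question is proportional to
\[
\prod_{i\le n}\prod_{j>n^4}\Big(1-\frac{x_i}{x_j}\Big)^\beta\
\exp\Big(-\frac k{2N\tau}\sum_{i\le n}x_i+\frac1\tau\sum_{i\le n}s_i\re\Tr\big(\jj^*(W^TU_0^TAU_0W)_{\{i\}}\big)\Big).
\]
The logarithm of the product is $O(n^3/n^4)$. The two terms in the exponential are $O(n^3/(N\tau))$ and $O(Kn^{5/2}/(\tau\sqrt N))$. By \eqref{param}, all three are $O(1/n)$, uniformly in $(x_i)_{i\le n}$ and $W$.
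\end{proof}

\begin{corollary}\label{hard}
For fixed $l$, $(p_0s_i)_{i\le l}$ converges in distribution to $(\fs_i)_{i\le l}$. Moreover, uniformly in $a>0$,
\begin{equation}\label{small}
\P\big(s_i<a\,i^{3/4}\text{ for some }i\le n\big)\le Ca+C/n .
\end{equation}
\end{corollary}

\begin{proof}
We use the Holley--Preston criterion \cite[Theorem 2.2]{KR}: if two probability densities on $\mathbb R^n$ satisfy $f(x)g(x')\le f(x\wedge x')g(x\vee x')$ for all $x,x'$, then $g$ stochastically dominates $f$.

The function $t\mapsto t_+^\beta$ is log-concave. So each factor in \eqref{gibbs}, and hence their product, is log-supermodular jointly in $((x_i)_{i\le n},\mathbf y)$. The criterion shows that $\nu_{\mathbf y}$ is stochastically increasing in $\mathbf y$. In addition, $\nu_{c\mathbf y}$ is the image of $\nu_{\mathbf y}$ under multiplication by $c>0$.

Let $\tilde x,\tilde{\mathbf y}$ come from an independent Gaussian matrix with $z=0$. Lemmas \ref{count} and \ref{conditional} apply to it, the latter with $A=0$ and $1$ in place of $\tau$. Thus, for some deterministic $\delta_N'\to0$, w.o.p.
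\[
(1-\delta_N')\tilde{\mathbf y}\le p_0^2\,\mathbf y\le(1+\delta_N')\tilde{\mathbf y}.
\]
It follows that for every increasing measurable $f:\mathbb R^n\to[0,1]$,
\[
\E f\big((1-\delta_N')\tilde x\big)-C/n\le\E f(p_0^2x)\le\E f\big((1+\delta_N')\tilde x\big)+C/n .
\]
Indicators of orthants give the convergence. The bound \eqref{small} follows from its Gaussian version, Lemma \ref{wegner}.
\end{proof}

By Lemma \ref{conditional}, we change all probabilities by $O(1/n)$ if we take $W$ Haar distributed and independent of $(\cF,S)$. We do so whenever we prove a convergence in probability or in law in the rest of this section.

\subsection{The size of the overlaps}

The upper left $d\times d$ corner of $\Omega$ is $W^TP_0W$, where $P_0=\sqrt NU_0^TJU_0$ is $\cF$-measurable. We find its size by applying Proposition \ref{transport} a second time.

\begin{lemma}\label{size}
We have $p_0\|P_0\|_2/d\to1$ in probability.
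\end{lemma}

\begin{proof}
Let $\eta=m/N$ and $\varpi_a=m/(S_{aa}^2+m^2)$. By \eqref{levi},
\[
h:=N^{-1}\partial_w\partial_{\bar w}L_\tau(z,\eta)=\sum_{a,b}\varpi_a\varpi_b|\Omega_{ab}|^2 .
\]
We first show that $h=1+o(1)$ w.o.p. For a function $f$ of $w$, let $\mathcal A_rf$ be its mean on the circle $|w-z|=r$, minus $f(z)$.

With $y$ as in \eqref{p}, let $\phi(w,\eta)=\log(|w|^2+y^2)-p^2$. Then $\partial_\eta\phi=2p$ and $\phi(w,0)=|w|^2-1$, and $L_\tau-N\phi\to0$ as the second argument tends to infinity. For $u\geq1$, both $q_\tau(w,u)$ and $p(w,u)$ equal $1/u+O(u^{-3})$. We use this for $u\ge N^{1/6}$ and Lemma \ref{local} for smaller $u$. Integration over $u\ge\eta$ gives
\[
L_\tau(w,\eta)=N(|w|^2-1)+O_\prec(N^{2/3}).
\]
By Proposition \ref{transport}, $L_\tau(w,\eta)=g(w)+O_\prec(1)$, where
\[
g(w)=L_0\big(w,\eta+p(w,\eta)\tau\big)-Np(w,\eta)^2\tau .
\]
Since $\eta+p\tau\ge c\tau$, the third derivatives of $g$ are $O(N\tau^{-3})$. So $\mathcal A_rg=r^2\partial_w\partial_{\bar w}g(z)+O(Nr^3\tau^{-3})$. The choice $r=N^{-1/9}$ shows that $\partial_w\partial_{\bar w}g(z)=N(1+o(1))$ w.o.p. The choice $r=N^{\e-1/2}$ then gives, w.o.p.,
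\begin{equation}\label{mean}
\mathcal A_rL_\tau(\cdot,\eta)=N^{2\e}(1+o(1)).
\end{equation}

On the other hand, write $G=|G|^{1/2}\,\mathcal U\,|G|^{1/2}$ with $\mathcal U$ unitary. In the basis of singular vectors,
\[
L_\tau\Big(z+\frac\zeta{\sqrt N},\eta\Big)-L_\tau(z,\eta)=\log\Big|\det\Big(1-\mathcal U\begin{pmatrix}0&\zeta\Gamma_m\\\bar\zeta\Gamma_m^*&0\end{pmatrix}\Big)\Big| .
\]
For $|\zeta|=N^\e$, by \eqref{Gamma}, the terms of order at least three in the expansion of the logarithm add up to $O(N^{3\e}K^3/\sqrt m)=o(1)$. The terms of order one and two have circular mean $N^{2\e}h$. Comparison with \eqref{mean} gives $h=1+o(1)$.

Let $h_d$ be the part of the sum $h$ with $a,b\le d$. The other terms involve a level $\alpha\geq cn$, and $\varpi_a\le Cm/\alpha^2$ on level $\alpha$. So \eqref{blocks} gives $h-h_d=O(K^2m/n)=o(1)$. Similarly,
\[
\sum_{a\le d}\varpi_a=q_\tau(\eta)+O(m/n)=p_0+o(1),\qquad\sum_a\varpi_a^2\le2/m .
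\]
Averaging over $W$ with \eqref{second}, we find $\E_Wh_d=(1+o(1))\,p_0^2\|P_0\|_2^2/d^2$.

Finally, $\|P_0\|\le CK\sqrt n$ by \eqref{Gamma}. So $W\mapsto\sqrt{h_d}$ is Lipschitz for $\|\cdot\|_2$, with constant $2\|P_0\|/m\le CK\sqrt n/m$. The Haar measure on $\mathrm U(d)$ satisfies a Poincar\'e inequality with constant $C/d$ \cite[Chapter 5]{Mec}. Hence the variance of $\sqrt{h_d}$ over $W$ is $O(K^2/m^2)=o(1)$. As $h_d\to1$ in probability, so does $\E_Wh_d$.
\end{proof}

\subsection{Proof of Proposition \ref{divisible}}

Split $S=\diag(S_1,S_2)$ and $\Omega=(\Omega_{ij})_{i,j=1,2}$ after the first $d$ indices. W.o.p.\ $S_1\le Cn$ and $S_2\ge cn$, so \eqref{Gamma} with $\mu=n$ gives
\[
\|\Omega_{12}S_2^{-1/2}\|\le CK,\qquad\|S_2^{-1/2}\Omega_{22}S_2^{-1/2}\|\le CK/\sqrt n=o(1).
\]
Fix $\varrho>0$. For $|\zeta|\le2\varrho$ the matrix $S_2J-\zeta\Omega_{22}$ is therefore invertible, and
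\[
\Omega_{12}(S_2J-\zeta\Omega_{22})^{-1}\Omega_{21}=W^T\Sigma(\zeta)W .
\]
Here $\Sigma(\zeta)\in\cM_d$ is $\cF$-measurable and holomorphic, and $\|\Sigma(\zeta)\|_2\le CK^2\sqrt d=o(d)$. By the Schur complement formula, the zeros of $\dd(SJ-\zeta\Omega)$ in this disc are those of
\[
D_n(\zeta)=\frac{\dd(S_1J-W^TP(\zeta)W)}{s_1\cdots s_n},\qquad P(\zeta)=\zeta P_0+\zeta^2\Sigma(\zeta).
\]
For $l\le n$ set
\[
D_l(\zeta)=\sum_{I\subset\{1,\dots,l\}}(-1)^{|I|}\,\frac{\dd\big((W^TP(\zeta)W)_I\big)}{\prod_{i\in I}s_i}.
\]
For $l=n$ this is the expansion of $D_n$ in principal minors, so the notation is consistent.

By Lemma \ref{size} and \eqref{small}, there is an $(\cF,S)$-measurable event of probability at least $1-Ca-o(1)$ on which $\|P(\zeta)\|_2\le C_\varrho d$ for $|\zeta|\le2\varrho$ and $s_i\ge a\,i^{3/4}$ for $i\le n$. On this event, Lemmas \ref{haar} and \ref{tail} and the mean value inequality give
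\begin{equation}\label{trunc}
\E_W\sup_{|\zeta|\le\varrho}|D_n(\zeta)-D_l(\zeta)|^2\le C_{a,\varrho}\,l^{-1/2}.
\end{equation}

Now fix $l$. By \eqref{second} and the mean value inequality, the $kl\times kl$ corner of $W^T\Sigma(\zeta)W$ tends to $0$ in probability, uniformly in $|\zeta|\le\varrho$. We have $\|P_0\|=o(d)$. So by Lemmas \ref{size} and \ref{haar}, the corner of $p_0W^TP_0W$ converges to that of $\mathsf G$, and is asymptotically independent of $(\cF,S)$. By Corollary \ref{hard}, $(p_0s_i)_{i\le l}$ converges to $(\fs_i)_{i\le l}$. The factors $p_0$ cancel in each term of $D_l$. Hence $D_l\to F_l$ in law, uniformly on $|\zeta|\le\varrho$.

Letting $l\to\infty$ and then $a\to0$ in \eqref{trunc}, we obtain $D_n\to F$ in the same sense. Since $F(0)=1$ and $\varrho$ is arbitrary, Hurwitz's theorem gives the convergence of the zeros.\qed

\section{Conclusion of the Proof}\label{s:end}

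It remains to pass from $M_\tau$ to $M$. Set
\[
\xi=\e/20,\qquad\eta_0=N^{-1-\xi},\qquad\eta_1=N^{-1-\xi/2},\qquad\eta_2=N^{-1-\xi/4},
\]
and write $\ell(\zeta,\eta)=L(z+\zeta/\sqrt N,\eta)$ for $M$, and $\ell_\tau$ for $M_\tau$. Throughout, $\zeta$ ranges over a fixed disc.

\subsection{Comparison of regularized determinants}

\begin{lemma}\label{compare}
Let $\pi_N$ be deterministic signed measures of bounded total variation, carried by pairs $(\zeta,\eta)$ with $\eta_0\le\eta\le1$. If $f$ and its first five derivatives are bounded, then
\[
\E f\Big(\int\ell\,\rd\pi_N\Big)-\E f\Big(\int\ell_\tau\,\rd\pi_N\Big)\to0 .
\]
\end{lemma}

\begin{proof}
We replace the independent entries of $M$ by those of $M_\tau$, one at a time. Every intermediate matrix is admissible. Since $\eta\im G_{aa}$ increases with $\eta$, Lemma \ref{local} gives $\im G_{aa}\prec N^\xi$ for all $\eta\ge\eta_0$. Next, $|G_{ab}|^2\le|G|_{aa}|G|_{bb}$, and
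\[
\frac1{\sqrt{x^2+\eta^2}}\le1+C\sum_{j\ge0:\,2^j\eta\le2}\frac{2^j\eta}{x^2+(2^j\eta)^2}.
\]
So $\max_{a,b}|G_{ab}|\prec N^\xi$, simultaneously for all $(\zeta,\eta)$ under consideration. By the resolvent identity, this persists when the entry being exchanged, which is $O_\prec(N^{-1/2})$, is multiplied by any number in $[0,1]$.

A derivative of order $j\geq1$ of $\log|\det(H-\ii\eta)|$ in the real and imaginary parts of this entry is a bounded sum of products of $j$ entries of $G$. Hence the derivatives of $f(\int\ell\,\rd\pi_N)$ up to order five are $O_\prec(N^{5\xi})$. They are also always $O(N^C)$.

We expand to fourth order around the matrix in which the entry is zero. By \eqref{flow}, off-diagonal entries of $M$ and $M_\tau$ have the same mixed moments up to order three, and their moments of order four differ by $O(\tau N^{-2})$. For diagonal entries, the means vanish and the moments of order two to four differ by $O(\tau/N)$. The total error is at most
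\[
N^{6\xi}\big(N^2(\tau N^{-2}+N^{-5/2})+N\cdot\tau N^{-1}\big)\to0 .\qedhere
\]
\end{proof}

\subsection{The regularization error}

Let $\mathcal E(\zeta)=\ell(\zeta,\eta_0)-\ell(\zeta,0)\ge0$, and define $\mathcal E_\tau$ in the same way.

\begin{lemma}\label{reg}
We have $\sup_\zeta\E\,\mathcal E_\tau(\zeta)\to0$. For each $\zeta$, $\mathcal E(\zeta)\to0$ in probability.
\end{lemma}

\begin{proof}
Here $\lambda_1$ is the least singular value at the point $z+\zeta/\sqrt N$. The quantity $\eta^2\Tr R$ increases with $\eta$, so by Lemma \ref{local} it is $O_\prec(1)$ for $\eta\le1/N$. Therefore, for any admissible matrix and $\eta\le\eta'\le1/N$,
\begin{equation}\label{gap}
\mathbf 1_{\lambda_1\ge\eta'}\big(\ell(\zeta,\eta)-\ell(\zeta,0)\big)\le2\eta^2\Tr(YY^*+\eta'^2)^{-1}\prec(\eta/\eta')^2 .
\end{equation}
For the same reason, $O_\prec(1)$ singular values lie below $1/N$, and $\mathcal E_\tau\prec1+\log(1+1/\lambda_1)$.

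Consider first $M_\tau$. As a function of one independent entry $Y_{ab}$, $\det Y$ is a polynomial of degree at most two, with logarithmic derivative $(2-\delta_{ab})(Y^{-1})_{ba}$. So $|(Y^{-1})_{ba}|$ is at most the sum of the inverse distances from $Y_{ab}$ to the roots. This entry has a density on $\C$ bounded by $N/\tau$, whence $\E|(Y^{-1})_{ba}|\le C\sqrt{N/\tau}$. (For $k=2$ the diagonal of $Y^{-1}$ vanishes.) Thus $\E\lambda_1^{-1}\le N^3$, and so $\E\,\mathcal E_\tau^2\le N^{o(1)}$. By \eqref{small} at the point $z+\zeta/\sqrt N$, we have $\P(\lambda_1<\eta_2)\le N^{-c}$. The first claim follows from \eqref{gap} with $\eta'=\eta_2$ and Cauchy--Schwarz.

The same two estimates show that $\ell_\tau(\zeta,2\eta_1)-\ell_\tau(\zeta,\eta_1)\to0$ in probability. By Lemma \ref{compare}, this also holds for $M$. But this difference is at least $\log(5/2)$ when $\lambda_1<\eta_1$. So $\P(\lambda_1<\eta_1)\to0$ for $M$, and \eqref{gap} with $\eta'=\eta_1$ gives the second claim.
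\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\varphi$ be smooth, real and supported in $|\zeta|<\varrho$. With $\zeta_i=\sqrt N(\sigma_i-z)$, Girko's formula reads
\begin{equation}\label{girko}
\sum_i\varphi(\zeta_i)=\frac1{4\pi k}\int\Delta\varphi(\zeta)\,\ell(\zeta,0)\,\rd^2\zeta .
\end{equation}
It suffices to show that this converges in law to $\sum_{F(\zeta)=0}\varphi(\zeta)$ for every such $\varphi$. The convergence holds with $\ell_\tau(\zeta,0)$ on the right by Proposition \ref{divisible}. It then holds with $\ell_\tau(\zeta,\eta_0)$ by Lemma \ref{reg}, and with $\ell(\zeta,\eta_0)$ by Lemma \ref{compare}. So we only need
\begin{equation}\label{last}
\int_{|\zeta|\le\varrho}\mathcal E(\zeta)\,\rd^2\zeta\to0\quad\text{in probability.}
\end{equation}

Let $\mathcal J$ be the mean of $\ell(\cdot,\eta_0)$ on the circle $|\zeta|=2\varrho$, minus $\ell(0,\eta_0)$. By Jensen's formula, the same functional of $\ell_\tau(\cdot,0)$ equals $2k\sum_i\log_+(2\varrho/|\zeta_i|)$, where the $\zeta_i$ are now those of $M_\tau$. This is tight, by Proposition \ref{divisible} and because $F(0)\ne0$. By Lemmas \ref{reg} and \ref{compare}, $\mathcal J$ is tight.

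Let $\psi$ be the harmonic function in $|\zeta|<2\varrho$ with boundary values $\ell(\cdot,\eta_0)$. By \eqref{levi}, $\ell(\cdot,\eta_0)$ is subharmonic, so it lies below $\psi$. Thus $u=\psi-\ell(\cdot,0)$ is superharmonic and $0\le\mathcal E\le u$. Moreover $u(0)=\mathcal J+\mathcal E(0)$ is bounded in probability. By the Riesz decomposition and Harnack's inequality, a nonnegative superharmonic function in this disc satisfies
\[
\|u\|_{L^2(|\zeta|\le\varrho)}\le C_\varrho\,u(0).
\]
So the $L^2$ norm of $\mathcal E$ on $|\zeta|\le\varrho$ is bounded in probability. For each $\delta>0$, the area of $\{\mathcal E>\delta\}$ in this disc tends to $0$ in probability, by Lemma \ref{reg} and Fubini's theorem. Cauchy--Schwarz gives \eqref{last}.\qed

\appendix
\section{The Local Law}

We prove Lemma \ref{local} by the standard Schur complement argument; see \cite{BK} for Wigner matrices. We use the large deviation bound stated there. For independent centered variables with bounded moments, and coefficients $(c_{ab})$ independent of them, a bilinear or sesquilinear form differs from its conditional mean by $O_\prec((\sum|c_{ab}|^2)^{1/2})$.

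To each block $i$ of $Y$ correspond $2k$ indices of $H$, namely $a$ and $N+a$ for $a$ in the block. Let $H_{[i]},G_{[i]}$ be the submatrices on these indices. Let $G^{(i)}$ be the resolvent of $H$ with these indices removed, and let $h_i$ be the $2k$ removed rows, restricted to the other columns. Then
\[
G_{[i]}^{-1}=H_{[i]}-\ii\eta-h_iG^{(i)}h_i^*,\qquad H_{[i]}=-\mathsf Z+O_\prec(N^{-1/2}),\qquad
\mathsf Z=\begin{pmatrix}0&w\jj\\\bar w\jj^*&0\end{pmatrix}.
\]
The nonzero entries of $h_i$ are $H_{a,N+b}=M_{ab}$ and $H_{N+a,b}=\vs\overline{M_{ab}}$, and they are independent of $G^{(i)}$. The two diagonal halves of $G^{(i)}$ have the same trace $\ii Nq^{(i)}$, and $|q^{(i)}-q|\le C/(N\eta)$ by interlacing. Since $\E M_{ab}^2=0$, the conditional mean of $h_iG^{(i)}h_i^*$ is the scalar matrix $\ii q^{(i)}$. Ward's identity gives $\|G^{(i)}\|_2^2=2Nq^{(i)}/\eta$.

Let $\Psi=(N(\eta\wedge1))^{-1/2}$ and $\hat y=\eta+q$. The number $y$ in \eqref{p} is at least $\sqrt{1-|w|^2}$. So for a small constant $c_1$, on the event $|q-p|\le c_1$ we have $\hat y\ge c$ and $q\le2$. On this event, using $\mathsf Z^2=|w|^2$,
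\begin{equation}\label{schur}
G_{[i]}=\big(-\mathsf Z-\ii\hat y+O_\prec(\Psi)\big)^{-1}=\frac{-\mathsf Z+\ii\hat y}{|w|^2+\hat y^2}+O_\prec(\Psi).
\end{equation}
Taking the trace and averaging over $i$, we get
\[
\hat y\,f(\hat y)=O_\prec(\Psi),\qquad f(v)=1-\frac\eta v-\frac1{|w|^2+v^2}.
\]
Now $f(y)=0$, and $vf'(v)=\eta/v+2v^2/(|w|^2+v^2)^2\ge c$ for $|v-y|\le c_1$. Here the first term is used when $\eta\ge1$ and the second when $\eta\le1$. Therefore
\[
\mathbf 1_{|q-p|\le c_1}|q-p|\prec\Psi .
\]
By a union bound over a fine grid and Lipschitz continuity, this and \eqref{schur} hold simultaneously for all $w$ and $N^{-1+\delta}\le\eta\le N$. For $\eta\geq N$ the lemma is trivial. For $\eta\ge1/c_1$ the indicator equals $1$, since $p,q\in(0,1/\eta]$. As $\Psi\le N^{-\delta/2}$, continuity in $\eta$ shows that w.o.p.\ it equals $1$ throughout. This proves the first estimate, and \eqref{schur} gives the second.\qed

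\section{Principal Minors and the Limiting Function}

We collect the elementary estimates used in Section \ref{s:noise}, and then construct $F$.

\begin{lemma}\label{wegner}
For a Gaussian matrix and any $a>0$, $\P(N\lambda_i<a\,i^{3/4}\text{ for some }i)\le Ca$. Consequently $\inf_i\fs_i\,i^{-3/4}>0$ almost surely.
\end{lemma}

\begin{proof}
Take $Y=B_t$ in \eqref{ito}, and recall that $B_t$ has the law of $\sqrt tB_1$. Differentiating the expectation at $t=1$ gives
\[
\frac{\eta^2}N\E\big((\Tr R)^2+\vs\Tr R^2\big)=\E\Tr(YY^*R)\le N .
\]
If $k=2$, the eigenvalues of $R$ are double, so $\Tr R^2\le(\Tr R)^2/2$. In both cases $\E q^2\le2$ for all $\eta>0$. Hence $\E\#\{i:N\lambda_i\le u\}\le3u$ for all $u>0$.

If $N\lambda_i<a\,i^{3/4}$ with $2^j\le i<2^{j+1}$, then at least $2^j$ points lie below $2a\,2^{3j/4}$. This has probability at most $6a\,2^{-j/4}$, and we sum over $j$. The bound passes to $(\fs_i)$ by the portmanteau theorem.
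\end{proof}

\begin{lemma}\label{haar}
Let $P\in\cM_d$ be deterministic and let $W$ be Haar distributed on $\mathrm U(d)$. Then
\begin{equation}\label{second}
\E|(W^TPW)_{ab}|^2=\frac{1+\vs\delta_{ab}}{d(d+\vs)}\|P\|_2^2,
\end{equation}
and for every set $I$ of $r$ blocks,
\begin{equation}\label{minor}
\E\big|\dd\big((W^TPW)_I\big)\big|^2\le r!\,\big(C\|P\|_2^2/d^2\big)^r .
\end{equation}
If $d\to\infty$ with $\|P\|_2/d\to1$ and $\|P\|/d\to0$, then each fixed corner of $W^TPW$ converges in law to that of $\mathsf G$.
\end{lemma}

\begin{proof}
The action of $\mathrm U(d)$ on $\cM_d$ is irreducible. By Schur's lemma, the covariance of $W^TPW$ is a multiple of \eqref{cov}. Summing over $a,b$ identifies the multiple and proves \eqref{second}.

For the rest we may assume $P=\diag(c_i\jj)$ with $c_i\ge0$. Let $W_{I',I}$ be the submatrix with row blocks $I'$ and column blocks $I$. The Cauchy--Binet formula, or its Pfaffian analogue, reads
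\[
\dd\big((W^TPW)_I\big)=\sum_{|I'|=r}(\det W_{I',I})^{2/k}\prod_{i\in I'}c_i .
\]
The terms are orthogonal, as one sees by multiplying the row blocks of $W$ by independent phases. By the arithmetic-geometric mean inequality,
\[
|\det W_{I',I}|^{4/k}\le\big(\|W_{I',I}\|_2^2/(kr)\big)^{2r}.
\]
The quantity in parentheses is an average of $kr$ variables with law $\mathrm{Beta}(kr,d-kr)$. Each has $2r$-th moment $\prod_{j<2r}\frac{kr+j}{d+j}\le(4r/d)^{2r}$. Finally $\sum_{|I'|=r}\prod_{i\in I'}c_i^2\le\|P\|_2^{2r}/r!$, and \eqref{minor} follows.

The first $kl$ columns of $W$ have the law of $\Xi(\Xi^*\Xi)^{-1/2}$, where $\Xi$ is a $d\times kl$ matrix of independent complex Gaussians of variance $1/d$. For fixed $l$, $\Xi^*\Xi\to1$ in probability. With $\Xi_i$ the row blocks, $\Xi^TP\Xi=\sum_ic_i\,\Xi_i^T\jj\,\Xi_i$ is a sum of independent centered terms. Its covariance is $\|P\|_2^2/d^2$ times \eqref{cov}. Since $\max_ic_i^2=o(\sum_ic_i^2)$, Lyapunov's central limit theorem applies.
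\end{proof}

\begin{lemma}\label{tail}
Let $l<l'$ and let $s_i\ge a\,i^{3/4}$ be deterministic. Let $P\in\cM_{kl'}$ be random, with a law invariant under $P\mapsto U^TPU$ for diagonal unitary $U$. Assume that $\E|\dd(P_I)|^2\le b^{|I|}|I|!$ for all $I$. Then
\[
\E\Big|\sum_{I\subset\{1,\dots,l'\},\ I\not\subset\{1,\dots,l\}}(-1)^{|I|}\frac{\dd(P_I)}{\prod_{i\in I}s_i}\Big|^2\le C_{a,b}\,l^{-1/2}.
\]
\end{lemma}

\begin{proof}
Multiplying the rows and columns of block $i$ by $e^{\ii\theta}$ multiplies $\dd(P_I)$ by $e^{2\ii\theta}$ if $i\in I$, and leaves it unchanged otherwise. So the terms are orthogonal. Let $e_r$ be the $r$-th elementary symmetric function of the numbers $s_i^{-2}$. The left side is at most
\[
\sum_{i>l}s_i^{-2}\ \sum_{r\ge0}b^{r+1}(r+1)!\,e_r .
\]
For $x\geq1$ we have $e_r\le x^{-r}\prod_i(1+xs_i^{-2})\le x^{-r}\exp(C_ax^{2/3})$. The choice $x=r^{3/2}$ gives $e_r\le C_a^r\,r^{-3r/2}$ for $r\geq1$, so the series in $r$ converges. The sum over $i$ is $O(a^{-2}l^{-1/2})$.
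\end{proof}

We can now justify \eqref{F}. Lemma \ref{haar} with $P=\sqrt dJ$ and Fatou's lemma give $\E|\dd(\mathsf G_I)|^2\le C^{|I|}|I|!$. Condition on $(\fs_i)$. Rotating the phase of block $l+1$ shows that $(F_l)_{l\geq1}$ is a martingale. By Lemmas \ref{wegner} and \ref{tail}, it is bounded in $L^2$, with values in the Hilbert space of square integrable holomorphic functions on any given disc. It therefore converges almost surely in these spaces, and hence locally uniformly.

\end{document}
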